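\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,a4wide}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\cv}{\mathcal V}
\newcommand{\cz}{\mathcal Z}
\newcommand{\cf}{\mathcal F}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\mathbf d}
\newcommand{\pv}{p\text{-}\mathrm{var}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Weak approximation of fractional SDEs beyond rough paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
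We prove a diffusion approximation theorem for fractional stochastic differential equations which needs no moments beyond those that make the underlying random walk converge. If the steps are attracted to an $\alpha$-stable law, $1<\alpha\le 2$, and each driving vector field generates a flow with bounded derivatives, the solutions converge for $1/(2\alpha)<H<1/\alpha$. In particular, a finite variance suffices for all $H\in(1/4,1/2)$. For $\alpha<2$ we obtain a solution theory for non-commuting equations driven by linear fractional stable motion, whose paths are unbounded on every interval, and we show that the threshold $1/(2\alpha)$ is sharp. The proof rests on a non-commutative Doss--Sussmann transformation. For fractional Brownian motion and arbitrary smooth coefficients, it reduces the rough equation to a Stratonovich equation and a Young equation.
\end{abstract}

\maketitle

\section{Introduction}

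Rough path theory \cite{FV,Gu,Ly} gives a meaning to equations of the form
\begin{equation}\label{eq:sde}
dy_t=\sum_{a=1}^d\si_a(y_t)\,dX^a_t+b(y_t)\,dt,\qquad t\in[0,T],
\end{equation}
for a large class of irregular signals $X$. Here $y_0\in\R^n$ is given, and $\si_1,\dots,\si_d,b$ are smooth vector fields, bounded together with all their derivatives. The leading example is fractional Brownian motion (fBm) with Hurst parameter $H>1/4$, and the value $1/4$ is known to be a true barrier \cite{CFe,CQ,Ha}.

The diffusion approximation problem asks which microscopic noises lead to such an equation in the limit. Marty \cite{Ma} studied it for $H>1/2$ and for $d=1$. Bardina, Nourdin, Rovira and Tindel \cite{BNRT} treated $H\in(1/3,1/2)$ in any dimension, for a fractionally filtered Kac--Stroock noise, and random walks were then considered in \cite{BRT}. Later work on non-Gaussian noise includes \cite{EKP,GLS} and, for singular equations in general and under high moment assumptions, \cite{CH}. Without a fractional filter the picture is essentially complete. It covers Brownian limits \cite{BFH} and L\'evy limits \cite{Ch,CF,KPP}, and bounded excursions at the jumps can be allowed \cite{CKM}.

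For non-commuting vector fields, the fractional results are obtained by showing that the driving signals converge as rough paths, hence uniformly. This leaves out much of the classical limit theory of fractional filters. If the steps have a finite variance, the filtered walk converges to fBm in finite-dimensional distributions (fdd) \cite{Da}. For $H<1/2$, however, uniform convergence requires essentially $1/H$ moments \cite{JN}, and with fewer moments the paths have spikes of diverging height. If the steps are attracted to an $\alpha$-stable law with $\alpha<2$, the limit is linear fractional stable motion \cite{As,AT}. For $H<1/\alpha$ its paths are unbounded on every interval \cite{Mae}, so that no rough path lies above them. To our knowledge, (\ref{eq:sde}) has not even been defined in this case when the $\si_a$ do not commute. The purpose of this article is to treat both situations.

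We now describe the result. Let $1<\alpha\le2$, and let $L=(L^1,\dots,L^d)$ have independent components, each a non-degenerate centered $\alpha$-stable L\'evy process. For $0<H<1/\alpha$ set
\begin{equation}\label{eq:X}
X_t=\int_0^t(t-r)^{H-\frac1\alpha}\,dL_r ,
\end{equation}
and $X_t=0$ for $t<0$. For $\alpha=2$ this is the Liouville fBm of \cite{BNRT}. We consider two approximations of $X$. The first is $X^\e=X*\rho_\e$, where $\rho$ is a smooth probability density supported in $[0,1]$ and $\rho_\e=\e^{-1}\rho(\cdot/\e)$. For the second, take any i.i.d.\ vectors $\eta_0,\eta_1,\dots$ with independent components such that $c_N^{-1}(\eta_0+\dots+\eta_{N-1})$ converges in law to $L_1$ for some constants $c_N>0$, and set
\begin{equation}\label{eq:XN}
X^N_t=\int_0^t\Big(t+\frac1N-r\Big)^{H-\frac1\alpha}\theta^N(r)\,dr,\qquad \theta^N(r)=\frac{N}{c_N}\,\eta_{\lfloor Nr\rfloor}.
\end{equation}
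Let $y^\e$ and $y^N$ be the classical solutions of (\ref{eq:sde}) driven by $X^\e$ and $X^N$.

The state space $M$ will be either $\R^n$ or a closed ball, and in the second case all the vector fields are tangent to the boundary. We call a vector field $v$ \emph{tame} if its flow satisfies
$$
\sup_{t\in\R}\,\sup_{x\in M}|D^k e^{tv}(x)|<\infty\qquad\text{for all }k\ge1.
$$

\begin{theorem}\label{thm:main}
Assume that $\si_1,\dots,\si_d$ are tame and that $1/(2\alpha)<H<1/\alpha$.
\begin{enumerate}
\item[(i)] There is a process $y$, which is continuous in probability and does not depend on $\rho$, such that $\sup_{t\le T}E[|y^\e_t-y_t|\wedge1]\to0$ as $\e\to0$. If $\alpha=2$, it is the rough path solution of (\ref{eq:sde}).
\item[(ii)] As $N\to\infty$, $y^N$ converges to $y$ in fdd, and in law for the topology of convergence in measure on $[0,T]$.
\end{enumerate}
Conversely, let $\alpha<2$, $d\ge2$ and $0<H\le1/(2\alpha)$. Then there are tame fields for which the one-dimensional marginals of $y^\e$ do not converge, along any sequence $\e\to0$, to those of a process that is continuous in probability at $0$.
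\end{theorem}

Thus a finite variance is enough in the whole range $1/4<H<1/2$, even when the driving signals do not stay bounded. Uniform convergence cannot hold in this generality, as constant vector fields show. Theorem \ref{thm:general} below extends (i) and (ii) to other L\'evy processes, to triangular arrays and to other filters.

Tameness is a condition on each field separately, and it imposes no relation on the Lie brackets. It holds for fields with a periodic flow. It holds for skew-symmetric linear fields on a ball, which covers equations on compact Lie groups. It also holds for any field $v$ that equals a constant $v_0$ outside a compact set and satisfies $\inf\langle v,v_0\rangle>0$, because its trajectories cross that set in bounded time. Hence \emph{every} family of fields that do not vanish at a point coincides near that point with a tame family. Some condition of this kind is needed: we show that one hyperbolic zero can destroy both (i) and (ii). We do not know the exact condition for flows whose derivatives grow polynomially.

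Since there is no rough path to work with, our proof follows a different route, in two steps.
\begin{enumerate}
\item We factor the solution as $y_t=G_t(z_t)$. The diffeomorphism $G_t$ lets the steps of the walk act one after the other, each with the weight that the filter gives it at time $t$. For fixed $t$ it is a composition of \emph{independent} maps, and it absorbs all the spikes. When the $\si_a$ commute, this is the transformation of Doss \cite{Do} and Sussmann \cite{Su}.
\item The process $z$ solves an equation $dz_t=A(dt,z_t)$, driven by a process $A$ with values in vector fields. An exact martingale decomposition shows that $A$ has twice the regularity of $X$. When $H>1/(2\alpha)$, it is continuous and of finite $p$-variation for some $p<2$, so that Young's theory applies.
\end{enumerate}
In particular the proof is a martingale argument, although \cite[Remark 3.2]{BNRT} observes that the usual martingale methods do not apply directly. In the Gaussian case the factorization passes to the limit, and it needs no tameness.

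\begin{theorem}\label{thm:factor}
Let $L=W$ be a standard Brownian motion, $1/4<H<1/2$ and $M=\R^n$. For each $t$, let $G_t$ be the value at $s=t$ of the flow of the Stratonovich equation
$$
dx_s=(t-s)^{H-\frac12}\sum_a\si_a(x_s)\circ dW^a_s,\qquad 0\le s\le t.
$$
The processes defined in (\ref{eq:Adelta}) below converge to a continuous process $A$, with values in the space $\cv$ of vector fields of Section \ref{sec:young}, which has finite $p$-variation for all $p>1/(2H)$. For every $y_0$ and $t$, the rough path solution of (\ref{eq:sde}) satisfies $y_t=G_t(z_t)$ almost surely, where $z$ solves the Young equation $dz_t=A(dt,z_t)$, $z_0=y_0$.
\end{theorem}

Iterated Stratonovich integrals in which the first argument of the Volterra kernel is frozen were used by Nualart and Tindel \cite{NT} to build a non-canonical rough path above fBm. The maps $G_t$ are a nonlinear counterpart of their construction.

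The article is organized as follows. Section \ref{sec:back} gathers the deterministic tools, and Section \ref{sec:approx} states the general approximation theorem. The main estimates are proved in Section \ref{sec:est} and the convergence results in Section \ref{sec:conv}. Section \ref{sec:sharp} contains the negative results, and two technical lemmas are left to Section \ref{sec:tech}.

\section{Background on flows and Young equations}\label{sec:back}

We write $f\lesssim g$ when $f\le Cg$, with $C$ depending only on the data that are fixed in the statement at hand.

\subsection{Flows}
Let $\|v\|_k$ be the $C^k_b(M)$ norm of a vector field $v$. For $\zeta\in\R^d$ set $\si(\zeta)=\sum_a\zeta^a\si_a$ and $\vp_\zeta=e^{\si(\zeta)}$. The pull-back of $v$ by a diffeomorphism $g$ is $g^*v=(Dg)^{-1}\,v\circ g$. Note that $(g\circ f)^*=f^*g^*$.

A set $\cz\subset\R^d$ is called \emph{tame} if $t\cz\subset\cz$ for $|t|\le1$, and $\sup_{\zeta\in\cz}\|D^k\vp_\zeta\|_\infty<\infty$ for all $k\ge1$. Every centered ball is tame, and so is the $a$-th coordinate axis if $\si_a$ is tame. Finite unions of tame sets are tame.

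\begin{lemma}\label{lem:flow}
Let $\cz$ be tame and $k\ge0$. Uniformly in $\zeta\in\cz$, we have $\|\vp_\zeta^*v\|_k\lesssim\|v\|_k$ and
\begin{align*}
\|\vp_\zeta^*v-v\|_k&\lesssim(|\zeta|\wedge1)\|v\|_{k+1},&
\|\vp_\zeta^*v-v-[\si(\zeta),v]\|_k&\lesssim(|\zeta|^2\wedge|\zeta|)\|v\|_{k+2},\\
\|\vp_\zeta-\id\|_k&\lesssim|\zeta|,&
\|\vp_\zeta-\id-\si(\zeta)\|_k&\lesssim|\zeta|^2\wedge|\zeta|.
\end{align*}
\end{lemma}

\begin{proof}
Since $(D\vp_\zeta)^{-1}=D\vp_{-\zeta}\circ\vp_\zeta$, the chain rule gives $\|\vp_\zeta^*v\|_k+\|v\circ\vp_\zeta\|_k\lesssim\|v\|_k$. The other bounds follow from Taylor's formula of order one or two in $t\in[0,1]$, using $\partial_t\vp_{t\zeta}^*v=\vp_{t\zeta}^*[\si(\zeta),v]$ and $\partial_t\vp_{t\zeta}=\si(\zeta)\circ\vp_{t\zeta}$.
\end{proof}

\subsection{Young equations}\label{sec:young}
Let $\cv$ be the space of vector fields on $M$ whose derivatives of order at most $3$ belong to $L^{4(n+1)}(M,(1+|x|)^{-n-1}dx)$. We use two properties of this space. First, the Sobolev embedding on unit balls gives
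\begin{equation}\label{eq:sob}
\|v\|_{C^2(M\cap B_R)}\lesssim R^{1/4}\|v\|_\cv,\qquad R\ge1,
\end{equation}
where $B_R$ is the centered ball of radius $R$. Second, $\cv$ is a closed subspace of a Lebesgue space with finite exponent larger than $2$. Hence martingale differences $D_j$ with values in $\cv$ satisfy
\begin{equation}\label{eq:type}
E\Big\|\sum_jD_j\Big\|_\cv^q\lesssim\sum_jE\|D_j\|_\cv^q,\qquad 1\le q\le2,
\end{equation}
see \cite[Chapter 10]{Pi}.

Let $A:[0,T]\to\cv$ be continuous and of finite $p$-variation, with $1\le p<2$. By
\begin{equation}\label{eq:young}
dz_t=A(dt,z_t),\qquad z_0=y_0,
\end{equation}
we mean the Young equation $dz_t=f(z_t)\,dA_t$, where $f(x):\cv\to\R^n$ is evaluation at $x$.

\begin{lemma}\label{lem:young}
For each $K$ there are $R$ and $C$ with the following property. If $A$ and $\tilde A$ have $p$-variation at most $K$, then any corresponding solutions $z,\tilde z$ of (\ref{eq:young}) with values in $M$ stay in $B_R$, and
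$$\sup_t|z_t-\tilde z_t|\le C\|A-\tilde A\|_{\pv}.$$
If $M=\R^n$, a solution exists on $[0,T]$.
\end{lemma}

\begin{proof}
For $f$ of class $C^2_b$, existence and the Lipschitz estimate are classical, see \cite[Chapter 1]{LCL} and \cite{Ga}. So we only need the bound $R$. By Young's inequality and (\ref{eq:sob}), there is $c>0$ such that $z$ moves by at most $1$ on any interval on which it stays in $B_R$ and $\|A\|_{\pv}\le cR^{-1/4}$. We can cut $[0,T]$ into at most $1+(K/c)^pR^{1/2}$ intervals on which the latter inequality holds. So $z$ cannot leave $B_R$ if $R$ is large.
\end{proof}

\subsection{The driving process}
From now on we write $\psi(t)=t^{-\ga}{\bf 1}_{t>0}$ and $X_t=\int_0^t\psi(t-r)\,dL_r$. Thus $\ga=1/\alpha-H$ in (\ref{eq:X}). Until the end of Section \ref{sec:conv} we work under the following assumption.

\begin{hypothesis}\label{hyp:L}
We have $\ga>0$, $1<q\le2$ and
$$2q\ga<1.$$
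The L\'evy process $L$ has independent components, its L\'evy measure integrates $|\zeta|^q\wedge1$, and it has no Gaussian part unless $q=2$. For each $a$, either $\si_a$ is tame or $L^a$ is continuous.
\end{hypothesis}

Once the finitely many large jumps are removed, $X_t$ is bounded in $L^q(\Omega)$. So $X$ has a version with integrable paths, and by the stochastic Fubini theorem
$$X^\e_t=(X*\rho_\e)_t=\int_0^t\psi_\e(t-r)\,dL_r,\qquad\psi_\e=\psi*\rho_\e .$$

\section{Approximating sequence}\label{sec:approx}

We allow the following steps and filters.

\begin{hypothesis}\label{hyp:steps}
For each $N$, the vectors $\xi^N_0,\xi^N_1,\dots$ are i.i.d.\ with independent components. The sum $\xi^N_0+\dots+\xi^N_{N-1}$ converges in law to $L_1$, and
\begin{equation}\label{eq:act}
\sup_NN\,E\big[|\xi^N_0|^q\wedge1\big]<\infty .
\end{equation}
For each $a$ such that $\si_a$ is not tame, $N\,P(|\xi^{N,a}_0|>N^{-\ga})\to0$.
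\end{hypothesis}

For $q=2$, (\ref{eq:act}) follows from the convergence in law \cite[Chapter 15]{Ka}. So if $\ga<1/4$ and the fields are tame, no integrability at all is required.

A Lipschitz function $\ka$ which vanishes on $(-\infty,0]$ is called \emph{$(h,K)$-admissible} if
$$
|\ka(t)|\le K(t+h)^{-\ga},\qquad|\ka'(t)|\le K(t+h)^{-\ga-1}\qquad\text{for almost all }t>0.
$$
We measure the distance between processes by $\dd(y,\tilde y)=\sup_{t\le T}E[|y_t-\tilde y_t|\wedge1]$.

\begin{theorem}\label{thm:general}
Assume Hypothesis \ref{hyp:L}.
\begin{enumerate}
\item[(i)] There is a process $y$, which is continuous in probability and does not depend on $\rho$, such that $\dd(y^\e,y)\to0$. If $L$ is a centered Brownian motion, $y$ is the rough path solution of (\ref{eq:sde}).
\item[(ii)] Assume also Hypothesis \ref{hyp:steps}. Let $\ka^N$ be $(1/N,K)$-admissible for a fixed $K$, with $\ka^N\to\psi$ locally uniformly on $(0,\infty)$. Then the solution of (\ref{eq:sde}) driven by $X^N_t=\sum_l\ka^N(t-l/N)\,\xi^N_l$ converges to $y$ in fdd, and in law for the topology of convergence in measure.
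\end{enumerate}
\end{theorem}

This implies parts (i) and (ii) of Theorem \ref{thm:main}. Indeed, $H>1/(2\alpha)$ means $2\alpha\ga<1$. Take $q=2$ if $\alpha=2$, and $q$ slightly larger than $\alpha$ otherwise. In the second case the components of $\eta_0$ have regularly varying tails of index $-\alpha$, and Karamata's theorem gives (\ref{eq:act}) for $\xi^N_l=\eta_l/c_N$. Finally, (\ref{eq:XN}) corresponds to the admissible kernel
$$\ka^N(t)=N\int_{(t-1/N)_+}^{t}(r+1/N)^{-\ga}\,dr,\qquad t\ge0 .$$

\begin{remark}
The independence of the components is used only to split each step along the coordinate axes. If the whole of $\R^d$ is a tame set, as it is for skew-symmetric linear fields, the steps need not be split. The convergence statements then hold for dependent components, with the same proof.
\end{remark}

\section{Uniform estimates in Theorem \ref{thm:general}}\label{sec:est}

In this section we show that the values of the filter near the origin have little effect on the solution. We fix $K$ and a tame set $\cz$, and consider the following data, where $0<h\le\delta\le1$.
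\begin{enumerate}
\item[(A1)] Times $t_1\le\dots\le t_\ell$ in $h\mathbb Z\cap[0,T]$, no value being taken more than $d$ times.
\item[(A2)] Independent vectors $\xi_1,\dots,\xi_\ell$ with $|E\xi_i|+E|\xi_i|^q+E|\xi_i|^3\le Kh$.
\item[(A3)] Two $(h,K)$-admissible kernels $\ka,\tilde\ka$ which agree on $[\delta,\infty)$, and such that $\ka(t)\xi_i$ and $\tilde\ka(t)\xi_i$ belong to $\cz$ for all $t$ and $i$.
\end{enumerate}
All constants below are uniform over these data. Set $\ka_i(t)=\ka(t-t_i)$. In this section $y$ denotes the solution of (\ref{eq:sde}) driven by $X_t=\sum_i\ka_i(t)\xi_i$. A tilde marks the objects built from $\tilde\ka$.

Define diffeomorphisms of $M$ by
$$
g_{t,i}=\vp_{\ka_i(t)\xi_i},\qquad G_{t,j}=g_{t,j}\circ\dots\circ g_{t,1},\qquad G_{t,0}=\id,\qquad G_t=G_{t,\ell},
$$
and vector fields by
\begin{equation}\label{eq:F}
F_u=\sum_i\ka_i'(u)\big(G_u^*\si(\xi_i)-G_{u,i}^*\si(\xi_i)\big),\qquad A_t=\int_0^t(F_u+G_u^*b)\,du .
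\end{equation}

\begin{lemma}\label{lem:factor}
We have $y_t=G_t(z_t)$, where $z$ solves (\ref{eq:young}).
\end{lemma}

\begin{proof}
Since $\partial_tg_{t,i}=\ka_i'(t)\,\si(\xi_i)\circ g_{t,i}$, the chain rule gives $(DG_t)^{-1}\partial_tG_t=\sum_i\ka_i'(t)\,G_{t,i}^*\si(\xi_i)$. Therefore
\begin{equation}\label{eq:Adot}
\dot A_t=G_t^*\big(\si(\dot X_t)+b\big)-(DG_t)^{-1}\partial_tG_t .
\end{equation}
Now differentiate the identity $y_t=G_t(z_t)$, taken as the definition of $z$, and note that $G_0=\id$.
\end{proof}

The point of (\ref{eq:F}) is that $F$ vanishes if only one $\xi_i$ is non-zero, however large it is. The next result is the core of the article. We write $A_{st}=A_t-A_s$ and $\tn{v}=(E\|v\|_\cv^q)^{1/q}$.

\begin{proposition}\label{prop:main}
Let $1/q<\beta\le1$ and $\theta\ge0$ satisfy $\beta+\theta<2/q-2\ga$. Then, for $0\le s\le t\le T$,
\begin{align}
\tn{A_{st}}&\lesssim|t-s|^\beta,&\tn{A_{st}-\tilde A_{st}}&\lesssim\delta^\theta|t-s|^\beta,\label{eq:Abound}\\
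\tn{G_t-\id}&\lesssim1,&\tn{G_t-\tilde G_t}&\lesssim\delta^\theta.\label{eq:Gbound}
\end{align}
\end{proposition}

Such exponents exist precisely because $2q\ga<1$.

\begin{proof}
Choose $q'\in(q,3]$ so close to $q$ that $\omega:=1/q'-2\ga$ satisfies $\beta+\theta<\omega+1/q$. Then
\begin{equation}\label{eq:exp}
\theta<\omega<1/q-2\ga\le1-2q\ga\le1-\ga-q\ga .
\end{equation}

\smallskip
\noindent{\it (i) Preliminary bounds.}
In steps (i) to (iv) the time $u$ is fixed and dropped from the notation. We discard the indices with $t_i\ge u$, which do not contribute for almost every $u$, and still call $\ell$ the last index. Set $r_i=u-t_i+h\in[h,T+1]$. By (A1), for $0\le c<1<c'$,
\begin{equation}\label{eq:sums}
\sum_{i\ge j}h\,r_i^{-c}\lesssim r_j^{1-c},\qquad\sum_{i\le j}h\,r_i^{-c'}\lesssim r_j^{1-c'}.
\end{equation}
By (A2), $E|\ka_i\xi_i|^q+|E\ka_i\xi_i|\lesssim h\,r_i^{-q\ga}$, and the sum of these numbers is bounded. So Lemma \ref{lem:moments} applies.

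Let $\cf_j$ be the $\si$-field generated by $\xi_1,\dots,\xi_j$, and define a deterministic operator on vector fields by $P_iv=E[g_i^*v]$. By independence, $P_i\cdots P_jv=E[(g_j\circ\dots\circ g_i)^*v]$. Lemma \ref{lem:moments} gives
\begin{equation}\label{eq:Gamma}
\|P_i\cdots P_jv\|_k\lesssim\|v\|_k,\qquad\|G_j^*v\|_\cv+\|v\circ G_j\|_\cv\le\Gamma_j\|v\|_3,
\end{equation}
where $\Gamma_j$ is $\cf_j$-measurable and has bounded moments of all orders. Since $|\zeta|^2\wedge|\zeta|\le|\zeta|^q$, Lemma \ref{lem:flow} gives
\begin{equation}\label{eq:P}
\|(P_i-1)v\|_k\lesssim h\,r_i^{-q\ga}\|v\|_{k+2},\qquad
\big(E\|(g_i^*-P_i)v\|_k^q\big)^{1/q}\lesssim h^{1/q}r_i^{-\ga}\|v\|_{k+1}.
\end{equation}

\smallskip
\noindent{\it (ii) Martingale decomposition.}
Introduce
\begin{align*}
w_j(\zeta)&=P_{j+1}\cdots P_\ell\,\si(\zeta),& a_j&=g_j^*\big(w_j(\xi_j)-\si(\xi_j)\big),\\
m_j&=\sum_{i>j}\ka_i'\,P_{j+1}\cdots P_{i-1}\,Ea_i,& V_j&=\sum_{i<j}\ka_i'\,\xi_i .
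\end{align*}
Here $w_j$ is deterministic and linear in $\zeta$, $m_j$ is deterministic, and $a_j$ depends only on $\xi_j$. Recall that $G^*=g_1^*\cdots g_\ell^*$. The conditional expectation of the $i$-th term of $F$ given $\cf_i$ is thus $\ka_i'G_{i-1}^*a_i$, and
$$
E[F|\cf_j]=\sum_{i\le j}\ka_i'\big(G_j^*w_j(\xi_i)-G_i^*\si(\xi_i)\big)+G_j^*m_j .
$$
Using $w_{j-1}=P_jw_j$ and $m_{j-1}=\ka_j'Ea_j+P_jm_j$, we obtain $F=m_0+\sum_jD_j$, with martingale differences
\begin{equation}\label{eq:D}
D_j=G_{j-1}^*\Big[(g_j^*-P_j)\big(w_j(V_j)+m_j\big)+\ka_j'\,(a_j-Ea_j)\Big].
\end{equation}

\smallskip
\noindent{\it (iii) Size of $D_j$.}
The following bounds hold for every $k$. We have $w_j-\si=\sum_{i>j}P_{j+1}\cdots P_{i-1}(P_i-1)\si$, so that (\ref{eq:sums})--(\ref{eq:P}) yield
\begin{equation}\label{eq:w}
\|w_j-\si\|_k\lesssim\sum_{i>j}h\,r_i^{-q\ga}\lesssim r_j^{1-q\ga}.
\end{equation}
Next, $Ea_j=(w_j-\si)(E\xi_j)+E[(g_j^*-1)(w_j-\si)(\xi_j)]$. By Lemma \ref{lem:flow} and the inequality $|\zeta|\wedge1\le|\zeta|^{q-1}$,
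\begin{equation}\label{eq:a}
\|\ka_j'a_j\|_k\lesssim|\xi_j|\,r_j^{-1-\ga}\|w_j-\si\|_k,\qquad
\|\ka_j'Ea_j\|_k\lesssim h\,r_j^{-1-q\ga}\|w_j-\si\|_{k+1}.
\end{equation}
Hence $\|\ka_j'Ea_j\|_k\lesssim h\,r_j^{-2q\ga}$. Since $2q\ga<1$, it follows that $\|m_j\|_k\lesssim1$ for all $j\ge0$.

We turn to $V_j$. Its mean is $O(r_j^{-\ga})$ by (\ref{eq:sums}). Also $E|\xi_i|^c\le Kh$ for all $c\in[q,3]$. We apply to $V_j-EV_j$ the inequality of von Bahr and Esseen if $q'\le2$, and that of Rosenthal if $q'>2$. This bounds its $L^{q'}$ norm by a multiple of $r_j^{1/q'-\ga-1}$, plus the smaller term $r_j^{1/2-\ga-1}$ in the second case. By H\"older's inequality,
\begin{equation}\label{eq:V}
\big\|\Gamma_{j-1}(1+|V_j|)\big\|_{L^q}\lesssim r_j^{1/q'-\ga-1}.
\end{equation}
We now condition on $\cf_{j-1}$ in (\ref{eq:D}), and use (\ref{eq:Gamma})--(\ref{eq:V}) and then (\ref{eq:exp}). The result is
\begin{equation}\label{eq:Dbound}
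\tn{D_j}\lesssim h^{1/q}\big(r_j^{\omega-1}+r_j^{-\ga-q\ga}\big)\lesssim h^{1/q}r_j^{\omega-1}.
\end{equation}

\smallskip
\noindent{\it (iv) Comparison of the two kernels.}
We claim that
\begin{equation}\label{eq:Ddiff}
\tn{D_j-\tilde D_j}\lesssim h^{1/q}(\delta/r_j)^\theta\,r_j^{\omega-1},\qquad\|m_0-\tilde m_0\|_k\lesssim\delta^\theta .
\end{equation}
Let $J$ be the last index with $u-t_J>\delta$, and $J=0$ if there is none. For $j>J$ we have $r_j\le2\delta$, and the first bound follows from (\ref{eq:Dbound}).

For $j\le J$, the objects $g_j,P_j,G_j,\ka_j',V_j$ are the same for both kernels. Thus $w_j-\tilde w_j=P_{j+1}\cdots P_J(w_J-\tilde w_J)$, and the first inequality in (\ref{eq:w}) gives $\|w_j-\tilde w_j\|_k\lesssim\delta^{1-q\ga}$. The bounds (\ref{eq:a}) hold for $a_j-\tilde a_j$, with $w_j-\tilde w_j$ in place of $w_j-\si$. Therefore
$$
\|\ka_j'(a_j-\tilde a_j)\|_k\lesssim|\xi_j|\,r_j^{-\ga-q\ga}(\delta/r_j)^{1-q\ga}
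$$
and, for $0\le j\le J$,
$$
\|m_j-\tilde m_j\|_k\lesssim\delta^{1-q\ga}\sum_{i\le J}h\,r_i^{-1-q\ga}+\sum_{i>J}h\,r_i^{-2q\ga}\lesssim\delta^{1-2q\ga}.
$$
Insert these three bounds in (\ref{eq:D}). Since $\delta\le r_j\le T+1$ and $\theta\le1-2q\ga$, we get (\ref{eq:Ddiff}).

\smallskip
\noindent{\it (v) Integration in time.}
The filtration $(\cf_j)$ does not depend on $u$, and $D_j(u)=0$ for $u<t_j$. Hence the integrals $\int_s^tD_j(u)\,du$ are again martingale differences. Let $f(x)=x^{\omega-1}{\bf 1}_{0<x\le T+1}$. By (\ref{eq:type}), (\ref{eq:Dbound}) and (A1),
$$
E\Big\|\sum_j\int_s^tD_j(u)\,du\Big\|_\cv^q
\lesssim\sum_jh\Big(\int_s^t{\bf 1}_{u>t_j}\,(u-t_j+h)^{\omega-1}du\Big)^q
\lesssim\int_\R\Big(\int_s^tf(u-x)\,du\Big)^qdx .
$$
Define $c>1$ by $1/c=1+1/q-\beta$. Then $f\in L^c$, because $\beta<\omega+1/q$. By Young's convolution inequality the last integral is at most $\|f\|_{L^c}^q|t-s|^{q\beta}$. Since $m_0$ is bounded, we conclude that $\tn{\int_s^tF_u\,du}\lesssim|t-s|^\beta$. The same computation, based on (\ref{eq:Ddiff}) and with $\omega-\theta$ in place of $\omega$, gives $\tn{\int_s^t(F_u-\tilde F_u)\,du}\lesssim\delta^\theta|t-s|^\beta$.

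\smallskip
\noindent{\it (vi) The drift and the map $G$.}
Fix $u$ again. For any $i\ge0$,
$$
G-G_i=\sum_{j>i}(g_j-\id)\circ G_{j-1},\qquad G^*b-G_i^*b=\sum_{j>i}G_{j-1}^*(g_j^*-1)b .
$$
By Lemma \ref{lem:flow} and (\ref{eq:Gamma}), the $j$-th term of either sum is $O(h^{1/q}r_j^{-\ga})$ in the norm $\tn{\cdot}$, and its conditional mean given $\cf_{j-1}$ is $O(h\,r_j^{-q\ga})$. So (\ref{eq:type}) bounds both sums by a multiple of $(\sum_{j>i}h\,r_j^{-q\ga})^{1/q}$. This is $O(1)$ for $i=0$ and $O(\delta^{1/q-\ga})$ for $i=J$. As $G_J=\tilde G_J$, we obtain (\ref{eq:Gbound}), together with $\tn{G^*b}\lesssim1$ and $\tn{G^*b-\tilde G^*b}\lesssim\delta^\theta$. With step (v), this proves (\ref{eq:Abound}).
\end{proof}

\begin{corollary}\label{cor:compare}
Let $0<\theta<1/q-2\ga$. The random variables $\delta^{-\theta}|y_t-\tilde y_t|$ are bounded in probability, uniformly over $t\le T$ and over the data (A1)--(A3).
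\end{corollary}

\begin{proof}
Choose $\beta$ as in Proposition \ref{prop:main}, and $p\in(1/\beta,q)$, so that $p<2$. By Lemma \ref{lem:var}, the variables
$$
\|A\|_{\pv},\quad\|\tilde A\|_{\pv},\quad\delta^{-\theta}\|A-\tilde A\|_{\pv},\quad\|\tilde G_t-\id\|_\cv,\quad\delta^{-\theta}\|G_t-\tilde G_t\|_\cv
$$
have bounded expectations. By Lemma \ref{lem:factor}, $y_t-\tilde y_t=(G_t-\tilde G_t)(z_t)+\tilde G_t(z_t)-\tilde G_t(\tilde z_t)$. On the event where the five variables are at most $K'$, Lemma \ref{lem:young} and (\ref{eq:sob}) bound this by $C(K')\delta^\theta$.
\end{proof}

For $q=2$ the condition on $\theta$ reads $\theta<2H-1/2$, which is the known Wong--Zakai rate for fBm \cite{FR}.

\section{Convergence in Theorems \ref{thm:general} and \ref{thm:factor}}\label{sec:conv}

We first remove the moment assumptions from Corollary \ref{cor:compare}. Write $y^N[\ka]$ for the solution of (\ref{eq:sde}) driven by $\sum_l\ka(t-l/N)\xi^N_l$.

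\begin{lemma}\label{lem:trunc}
Assume Hypothesis \ref{hyp:steps} and fix $K$. There is a function $\varpi$, with $\varpi(\delta)\to0$ as $\delta\to0$, such that
$$\limsup_{N\to\infty}\dd\big(y^N[\ka^N],y^N[\tilde\ka^N]\big)\le\varpi(\delta)$$
whenever $\ka^N$ and $\tilde\ka^N$ are $(1/N,K)$-admissible for large $N$ and agree on $[\delta,\infty)$.
\end{lemma}

\begin{proof}
Let $h=1/N$. Split each $\xi^N_l$ into its $d$ projections on the coordinate axes. These are independent, and we attach all of them to the time $lh$. Let $R\ge1$. If $\si_a$ is tame, replace the $a$-th projection by $0$ when its size exceeds $R$. If $\si_a$ is not tame, do so when its size exceeds $h^\ga$.

By the convergence criteria for triangular arrays \cite[Chapter 15]{Ka}, the truncated means $N\,E[\xi_0^{N,a};|\xi_0^{N,a}|\le R]$ are bounded in $N$, and $\limsup_NN\,P(|\xi_0^N|>R)\to0$ as $R\to\infty$. For a field which is not tame, lowering the level from $R$ to $h^\ga$ changes these quantities by $o(1)$. So the modified steps satisfy (A2), with a constant depending on $R$. They satisfy (A3), where $\cz$ is the union of the tame axes and the ball of radius $K$. Moreover, the upper limit in $N$ of the probability that some step in $[0,T]$ is modified tends to $0$ as $R\to\infty$. It remains to apply Corollary \ref{cor:compare} for each $R$.
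\end{proof}

Fix a smooth function $\chi$ which equals $0$ on $(-\infty,1/2]$ and $1$ on $[1,\infty)$. Set $\chi_\delta=\chi(\cdot/\delta)$ and $\psi^\delta=\psi\chi_\delta$. If $h\le\delta$, multiplication by $\chi_\delta$ preserves admissibility, up to a fixed factor in $K$. The kernels $\psi^\delta$, $\psi_\e$ and $\psi_\e\chi_\delta$ are $(h,K)$-admissible for $h\le\delta\wedge\e$, with $K$ independent of $\delta$ and $\e$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
{\it (i) Construction of $y$.}
For a smooth kernel $\ka$ vanishing on $(-\infty,0]$, let $y[\ka]$ be the solution of (\ref{eq:sde}) driven by the smooth path
$$X[\ka]_t=\int_0^t\ka(t-r)\,dL_r=\int_0^t\ka'(t-r)L_r\,dr .$$
The increments $\xi^N_l=L_{(l+1)/N}-L_{l/N}$ satisfy Hypothesis \ref{hyp:steps}. For these steps, the driver of $y^N[\ka]$ is obtained by replacing $L_r$ with $L_{\lceil Nr\rceil/N}$ in the last integral. It converges almost surely to $X[\ka]$, with all its derivatives. So Lemma \ref{lem:trunc} gives
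$$
\dd\big(y[\psi^\delta],y[\psi^{\delta'}]\big)\le\varpi(\delta)\quad\text{for }\delta'<\delta,\qquad\dd\big(y[\psi_\e],y[\psi_\e\chi_\delta]\big)\le\varpi(\delta).
$$
By the first bound, $y[\psi^\delta]$ converges for $\dd$ to a process $y$ which does not involve $\rho$. This process is continuous in probability, and we take a measurable version of it. For fixed $\delta$, $\psi_\e\chi_\delta\to\psi^\delta$ with all derivatives as $\e\to0$, so that $y[\psi_\e\chi_\delta]\to y[\psi^\delta]$ uniformly. Since $y^\e=y[\psi_\e]$, the second bound yields $\dd(y^\e,y)\to0$.

\smallskip
\noindent{\it (ii) The Gaussian case.}
Let $L$ be a centered Brownian motion and $H=1/2-\ga$. By the Mandelbrot--Van Ness formula, each component of $X$ is a multiple of an fBm plus a process whose derivative has $L^2$ norm $Ct^{H-1}$. The latter process is absolutely continuous, so its mollifications converge in $1$-variation. The mollifications of fBm converge to its canonical rough path for $H>1/4$ \cite[Chapter 15]{FV}. By continuity of translations and of the solution map \cite[Chapters 9 and 10]{FV}, $y^\e$ converges to the rough path solution.

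\smallskip
\noindent{\it (iii) Convergence of the walks.}
Fix $\delta$, and let $X^{N,\delta}$ be the driver of $y^N[\ka^N\chi_\delta]$. Truncate the steps as in Lemma \ref{lem:trunc}. Then $E|\dot X^{N,\delta}_t|^q$ is bounded in $N$ and $t$. Bounded subsets of $W^{1,q}([0,T])$ are relatively compact in $p$-variation for $1<p<2$. So the sequence $X^{N,\delta}$, with or without truncation, is tight in that topology.

Since $\ka^N\chi_\delta\to\psi^\delta$ uniformly on $[0,T]$, the same truncation shows that, for each $t$,
$$X^{N,\delta}_t-\int_0^t(\psi^\delta)'(t-r)L^N_r\,dr\longrightarrow0\quad\text{in probability},\qquad L^N_r=\sum_{l\le Nr}\xi^N_l .$$
The walks $L^N$ converge in law to $L$ in the Skorokhod space \cite[Chapter 16]{Ka}. Hence $X^{N,\delta}\to X[\psi^\delta]$ in law in $p$-variation, and $y^N[\ka^N\chi_\delta]\to y[\psi^\delta]$ in law for the uniform topology. On the other hand, Lemma \ref{lem:trunc} gives
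$$\lim_{\delta\to0}\limsup_{N\to\infty}\dd\big(y^N[\ka^N],y^N[\ka^N\chi_\delta]\big)=0.$$
The distance $\dd$ controls both the values at finitely many times and convergence in measure. We conclude by \cite[Theorem 3.2]{Bi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
Here $q=2$ and $2/q-2\ga=2H$. Let $G^\delta_t$ be defined like $G_t$, with $\psi^\delta(t-s)$ in place of $(t-s)^{H-1/2}$. It is a diffeomorphism, and it is smooth in $(t,x)$ \cite{Ku}. Set
\begin{equation}\label{eq:Adelta}
A^\delta_t=\int_0^t\Big[(G^\delta_u)^*\big(\si(\dot X[\psi^\delta]_u)+b\big)-(DG^\delta_u)^{-1}\partial_uG^\delta_u\Big]du .
\end{equation}
By the chain rule, $y[\psi^\delta]_t=G^\delta_t(z^\delta_t)$, where $z^\delta$ solves (\ref{eq:young}) with driver $A^\delta$.

We use Section \ref{sec:est} with $t_i=(i-1)h$, $\ka=\psi^\delta$, $\tilde\ka=\psi^{\delta'}$, where $h\le\delta'<\delta$, and with $\cz$ a ball. For $\xi_i$ we take $W_{ih}-W_{(i-1)h}$, replaced by $0$ if its size exceeds $h^\ga$. With probability tending to one as $h\to0$, no replacement occurs. Denote the resulting objects by $G^{\delta,h}$ and $A^{\delta,h}$.

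For fixed $(t,x)$, $G^{\delta,h}_t(x)$ is the classical Wong--Zakai approximation of $G^\delta_t(x)$, and it converges in probability. The maps $(t,x)\mapsto(t,g_{t,i}(x))$ are time-one maps of vector fields on $\R^{1+n}$ which are linear in $\xi_i$, with $C^k$ norms at most $C_{k,\delta}|\xi_i|$. The proof of Lemma \ref{lem:moments} applies to them, and bounds the moments of all derivatives of $G^{\delta,h}$ in $(t,x)$, uniformly in $h$. So $G^{\delta,h}\to G^\delta$ in probability, locally uniformly with all derivatives. By (\ref{eq:Adot}), $A^{\delta,h}\to A^\delta$ in the same sense.

By Fatou's lemma, the pairs $(A^\delta,A^{\delta'})$ and $(G^\delta,G^{\delta'})$ satisfy (\ref{eq:Abound}) and (\ref{eq:Gbound}). In particular $A^\delta$ is continuous in $\cv$, by Kolmogorov's criterion. Given $p\in(1/(2H),2)$, choose $\beta\in(1/p,2H)$ and $0<\theta<2H-\beta$. Lemma \ref{lem:var} shows that $A^\delta$ converges in probability, in $p$-variation, to a process $A$. Also $G^\delta_t-\id$ converges in $\cv$, and its limit is $G_t-\id$ because $\psi^\delta\to\psi$ in $L^2([0,T])$. Lemma \ref{lem:young} allows us to pass to the limit in $y[\psi^\delta]_t=G^\delta_t(z^\delta_t)$. The left-hand side tends to the rough path solution, by steps (i) and (ii) of the previous proof.
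\end{proof}

\section{Sharpness in Theorem \ref{thm:main}}\label{sec:sharp}

\subsection{The threshold}
Let $\Omega_1,\Omega_2$ be skew-symmetric matrices which do not commute, and let $\Omega(\zeta)=\zeta^1\Omega_1+\zeta^2\Omega_2$. Let $U^\e$ solve
$$\dot U^\e_t=\Omega(\dot X^\e_t)U^\e_t,\qquad U^\e_0=I .$$
This is an equation with tame fields on a ball of the Euclidean space of matrices, and $U^\e_t$ is orthogonal. We write $|\cdot|$ for the operator norm. The last assertion of Theorem \ref{thm:main} follows from the next result by taking $T$ small.

\begin{proposition}
Let $1<\alpha<2$ and $0<H\le1/(2\alpha)$. For every $T>0$,
$$
\liminf_{\e\to0}\Big(E|U^\e_T-I|+\frac1T\int_0^TE|U^\e_s-I|\,ds\Big)\ge\frac18 .
$$
\end{proposition}

\begin{proof}
Here $\ga<1$ and $2\alpha\ga\ge1$. Suppose that the quantity in parentheses is at most $1/8$ along a sequence $\e\to0$, and write $U=U^\e$. We shall see that pairs of nearby jumps then contribute too much variance.

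\smallskip
\noindent{\it (i) The second chaos.}
Let $\nu_a$ be the L\'evy measure of $L^a$. View $U_T$ as a function of the Poisson measure of jumps of $L$, and let $\Delta$ be its second difference when two points are added. By the Fock space identity \cite[Theorem 1.1]{LP}, the integral of $|E\Delta|^2$ against the intensity of the two points is at most a multiple of $E|U_T|^2=1$. We add a jump $\e^\ga x_1$ to $L^1$ at time $s$, and a jump $\e^\ga x_2$ to $L^2$ at time $s+\e r$, where $r>0$. With $\mu=dr\,\nu_1(dx_1)\nu_2(dx_2)$, scaling gives
\begin{equation}\label{eq:fock}
\e^{1-2\alpha\ga}\int_0^T\!\!\int|E\Delta|^2\,d\mu\,ds\le C .
\end{equation}

\smallskip
\noindent{\it (ii) The effect of two jumps.}
The two jumps add $f((t-s)/\e)$ to $(X^{\e,1}_t,X^{\e,2}_t)$, where $f(t)=(x_1\psi_1(t),x_2\psi_1(t-r))$ and $\psi_1=\psi*\rho$. The path $f$ has finite length on $[0,\infty)$. Let $S=S(r,x)$ be the value at infinity of the solution of $\dot S_t=\Omega(\dot f_t)S_t$, $S_0=I$.

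The perturbed solution at time $s+\e t$ equals $U_{s+\e t}R_t$, where $R_0=I$ and $\dot R_t=U_{s+\e t}^{-1}\Omega(\dot f_t)U_{s+\e t}R_t$. All these matrices are orthogonal, so
$$|R_t-U_s^{-1}S_tU_s|\le2\int_0^t|U_{s+\e u}-U_s|\,|\Omega(\dot f_u)|\,du .$$
Now $E|\dot X^\e_t|\lesssim\|\psi_\e'\|_{L^\alpha}\lesssim\e^{H-1}$, and thus $E|U_{s+\e u}-U_s|\lesssim(u\e^H)\wedge1$. By dominated convergence, the perturbed solution at time $T$ is $U_TU_s^{-1}SU_s+o(1)$ in $L^1$. If only one of the jumps is added, the same holds with $S=I$, because $\psi_1$ vanishes at $0$ and at infinity. So for fixed $(r,x)$ and $s<T$,
$$E\Delta=E\big[U_TU_s^{-1}(S-I)U_s\big]+o(1).$$
The norm of the last expectation is at least $|S-I|\,(1-E|U_T-I|-2E|U_s-I|)$. The mean over $s$ of the second factor is at least $3/4$. Restrict (\ref{eq:fock}) to sets of finite $\mu$-measure, and use bounded convergence and Jensen's inequality. We find that $Q=\int|S-I|^2d\mu$ is finite if $2\alpha\ga=1$, and is zero if $2\alpha\ga>1$.

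\smallskip
\noindent{\it (iii) Lower bound on $Q$.}
Let $S^\delta(x)$ be defined like $S$, from the path $(x_1\psi_\delta(t),x_2\psi_\delta(t-1))$, where $\psi_\delta=\psi*\rho_\delta$. Then $S(r,r^\ga x)=S^{1/r}(x)$, so that
$$
Q=\int_0^\infty r^{-2\alpha\ga}\int|S^{1/r}(x)-I|^2\,\nu_1(dx_1)\nu_2(dx_2)\,dr .
$$
Put $O_t=\exp(x_2\psi_\delta(t-1)\Omega_2)$. Factoring out $O_t$, we see that $S^\delta(x)=Y_\infty$, where
$$\dot Y_t=x_1\psi_\delta'(t)\,O_t^{-1}\Omega_1O_t\,Y_t\quad(t\ge1),\qquad Y_1=\exp(x_1\psi_\delta(1)\Omega_1).$$
By dominated convergence, $S^\delta(x)$ tends as $\delta\to0$ to the continuous function $S^0(x)$ given by the same equation with $\psi$ in place of $\psi_\delta$. Moreover, as $x_2\to0$,
\begin{align*}
\partial_{x_1}S^0(0,x_2)&=\int_1^\infty\psi'(t)\big(O_t^{-1}\Omega_1O_t-\Omega_1\big)dt\\
&=x_2\,[\Omega_1,\Omega_2]\int_1^\infty\psi'(t)\psi(t-1)\,dt+o(x_2).
\end{align*}
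The last integral is finite and negative. Hence the open set $\{S^0\ne I\}$ meets all four quadrants, and it has positive $\nu_1\otimes\nu_2$-measure. By Fatou's lemma, the inner integral in $Q$ is bounded below by a positive constant for large $r$. So $Q>0$, and $Q=\infty$ if $2\alpha\ga=1$. This contradicts step (ii).
\end{proof}

\subsection{The assumption on the flows}
The field $\tanh$ is not tame, because of its hyperbolic zero at the origin.

\begin{proposition}
Let $n=d=T=1$, $\si_1=\tanh$, $b=1$ and $y_0=0$.
\begin{enumerate}
\item[(a)] Let $\alpha=2$, and let $\eta_0$ be symmetric with $P(|\eta_0|>x)=x^{-p}$ for $x\ge1$, where $2<p<1/H$. Then $(y^N_1)$ is not tight.
\item[(b)] Let $1<\alpha<2$, $0<H<1/\alpha$, and let $L$ be symmetric. Then $(y^\e_1)$ is not tight.
\end{enumerate}
\end{proposition}

\begin{proof}
For a Lipschitz driver $x$ we have $d\sinh y=\sinh y\,dx+\cosh y\,dt$. Hence
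$$\sinh y_1\ge e^{x_1}\int_0^1e^{-x_t}\,dt .$$
Since $X^N_1$ and $X^\e_1$ are tight, it suffices to show that the integral is not.

(a) Let $i$ be the index of the largest $|\eta_l|$ with $l<N$. The mean of $X^N$ over $[i/N,(i+1)/N]$ has the form $\sum_{l\le i}e_{i-l}\eta_l$, where $e_0\ge cN^{-H}$ and $\sum_{l<N}e_l^2\lesssim1$. Given $i$, the other steps are centered and uncorrelated, with second moments at most $E\eta_0^2$. So their contribution is bounded in $L^2$. The step $\eta_i$ is of order $N^{1/p}$, and it is negative with probability $1/2$. Let $0<c'<1/p-H$. By Jensen's inequality, $\int_0^1e^{-X^N_t}dt\ge N^{-1}\exp(N^{c'})$ with probability at least $1/2-o(1)$.

(b) Let $\tau$ be the time of the first jump of $L$ of size larger than $1$. With positive probability, $\tau<1$ and this jump is negative. The part of $X$ due to the jumps of size at most $1$ is independent of the larger jumps, and it is bounded in $L^1(\Omega)$. So on our event the mean of $X$ over $[\tau,\tau+r]$ is at most $-r^{-\ga}$ plus a term which is bounded in probability as $r\to0$. Jensen's inequality gives $\int_0^1e^{-X_t}dt=\infty$ on this event. We conclude by Fatou's lemma, since $X^\e\to X$ almost everywhere.
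\end{proof}

\section{Some technical lemmas}\label{sec:tech}

The first lemma is a discrete form of the usual moment bounds for stochastic flows \cite{Ku}. Thanks to tameness, it needs no moments of the steps beyond the $q$-th.

\begin{lemma}\label{lem:moments}
Let $1\le q\le2$, and let $\zeta_1,\dots,\zeta_j$ be independent vectors with values in a tame set. Assume that the numbers $\lambda_i=E|\zeta_i|^q+|E\zeta_i|$ have sum at most $K$. Then $G=\vp_{\zeta_j}\circ\dots\circ\vp_{\zeta_1}$ satisfies, for all $k\ge1$ and $r\ge2$ and uniformly in $j$,
\begin{equation}\label{eq:jets}
\sup_xE\big[|D^kG(x)|^r+|DG(x)^{-1}|^r\big]\lesssim1 .
\end{equation}
Consequently $\|E[G^*v]\|_k\lesssim\|v\|_k$ for all $k\ge0$. Moreover $\|G^*v\|_\cv+\|v\circ G\|_\cv\le\Gamma\|v\|_3$ for all $v$, where $\Gamma$ is a function of $G$ with bounded moments of all orders.
\end{lemma}

\begin{proof}
Given a smooth map $g$, let $\mathcal J(g,x)$ be the linear operator on polynomials of degree at most $k$ which sends $\pi$ to the Taylor polynomial of order $k$ at $0$ of $\pi(g(x+\cdot)-g(x))$. Its matrix entries are polynomials in $Dg(x),\dots,D^kg(x)$, and they include these derivatives up to constant factors. The chain rule reads
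$$\mathcal J(g\circ f,x)=\mathcal J(f,x)\,\mathcal J(g,f(x)).$$
By tameness and Lemma \ref{lem:flow}, $\mathcal J(\vp_\zeta,x)-I$ is $O(|\zeta|\wedge1)$. It is also the sum of a term linear in $\zeta$, with bounded coefficients, and a remainder $O(|\zeta|^2\wedge|\zeta|)$. Both bounds are uniform in $x$. Hence $\mathcal J(G,x)=Y_j$, where $Y_0=I$, $Y_i=Y_{i-1}(I+B_i)$ and
$$|B_i|\lesssim|\zeta_i|\wedge1,\qquad\big|E[B_i\,|\,\zeta_1,\dots,\zeta_{i-1}]\big|\lesssim\lambda_i .$$
For the Hilbert--Schmidt norm and bounded $B$, Taylor's formula gives
$$|Y+YB|^r\le|Y|^r+r|Y|^{r-2}\langle Y,YB\rangle+C|Y|^r|B|^2 .$$
Since $|\zeta|^2\wedge1\le|\zeta|^q$, we get $E|Y_i|^r\le(1+C\lambda_i)E|Y_{i-1}|^r$, and so $E|Y_j|^r\lesssim e^{CK}$. The matrices $Dg(x)^{-1}$ obey the same chain rule and the same bounds, their columns being the pull-backs of constant fields. This proves (\ref{eq:jets}).

The derivatives of order at most $k$ of $G^*v$ and of $v\circ G$ at $x$ are bounded by $\Gamma^{(k)}(x)\|v\|_k$, where $\Gamma^{(k)}(x)$ is a polynomial in $|DG(x)^{-1}|$ and $|DG(x)|,\dots,|D^{k+1}G(x)|$. Taking expectations gives the first consequence. For the second, let $\Gamma$ be a multiple of the norm of $\Gamma^{(3)}$ in $L^{4(n+1)}(M,(1+|x|)^{-n-1}dx)$. The weight is integrable, so Jensen's inequality and (\ref{eq:jets}) bound the moments of $\Gamma$.
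\end{proof}

The second lemma is a version of the Besov-variation embedding \cite[Appendix A]{FV}.

\begin{lemma}\label{lem:var}
Let $A$ be a continuous $\cv$-valued process with $\tn{A_{st}}\le C_0|t-s|^\beta$, and let $1\le1/\beta<p\le q$. Then $E\|A\|_{\pv}\lesssim C_0$.
\end{lemma}

\begin{proof}
Let $A^{(l)}$ be the linear interpolation of $A$ on the grid of mesh $2^{-l}T$. The difference $A^{(l+1)}-A^{(l)}$ is a sum of $2^l$ tent functions on consecutive intervals. Their heights $h_i$ have $L^q$ norms $O(C_02^{-l\beta})$, and the $p$-variation of the sum is at most a multiple of $(\sum_ih_i^p)^{1/p}$. Hence $E\|A^{(l+1)}-A^{(l)}\|_{\pv}\lesssim C_02^{l(1/p-\beta)}$, which is summable in $l$. Since $A^{(l)}\to A$ pointwise and $\|A^{(0)}\|_{\pv}=\|A_{0T}\|_\cv$, the claim follows.
\end{proof}

\end{document}
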